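# Regularity of Mumford–Shah crack fronts in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the singular set of a Mumford–Shah minimizer in $\mathbb R^n$ is close to a half-hyperplane in a ball, then in a smaller ball it is a $C^{1,\alpha}$ hypersurface with $C^{1,\alpha}$ boundary. No topological or regularity assumption is made on the singular set. This was previously known only for $n=2$. The theorem also holds for almost minimizers, for which it appears to be new even in the plane.

## 1. Introduction

### 1.1 Setting

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be open. For $u,u'\in SBV_{\rm loc}(\Omega)$ put
$$E(u,A)=\int_A|\nabla u|^2+\mathcal H^{n-1}(S_u\cap A),\qquad d(u,u';A)=\int_A\min\{|u-u'|,1\}.$$
We consider functions of locally finite energy. We write $K$ for the closure of $S_u$ and $\nu$ for its unit normal.

* $u$ is an **$(\omega,\beta)$-almost minimizer**, where $0<\beta\le1$, if $E(u,B_r)\le E(u',B_r)+\omega r^{n-1+\beta}$ for all balls $B_r\Subset\Omega$ and all $u'$ with $\{u\ne u'\}\Subset B_r$.
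* $u$ is a **$\Lambda$-minimizer** if $E(u,A)\le E(u',A)+\Lambda\, d(u,u';A)$ whenever $A\Subset\Omega$ is open and $\{u\ne u'\}\Subset A$. A $0$-minimizer is a **minimizer**.

A $\Lambda$-minimizer is a $(C\Lambda,1)$-almost minimizer. By truncation, a bounded minimizer of the full functional $E+\lambda\int|u-u_0|^2$, with $u_0\in L^\infty$, is a $\Lambda$-minimizer. For $r\le 1$, the rescaling
$$u_{x,r}(\xi)=r^{-1/2}u(x+r\xi)$$
replaces $\omega$ by $\omega r^\beta$ and $\Lambda$ by $\Lambda r$.

Write $x=(z,y)\in\mathbb C\times\mathbb R^m$, where $m=n-2$ and $z=x_1+ix_2=re^{i\phi}$ with $|\phi|<\pi$. The model singularity and its singular set are
$$U(z,y)=a\sqrt r\,\sin\frac\phi2,\qquad a=\sqrt{2/\pi},\qquad H=\{x_2=0,\ x_1\le0\}.$$
A **flat front** is a function $V=c+U\circ\mathcal R$, with $c\in\mathbb R$ and $\mathcal R$ an isometry. Its **edge** is $\mathcal R^{-1}(\{z=0\})$. For $n=2$ this is the cracktip.

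### 1.2 Previous results

In the plane, Bonnet and David [BD] proved that the cracktip is a minimizer. David [Dav] showed that a singular set close to a half-line is a single arc, which might spiral at its end. Andersson and Mikayelyan [AM] and De Lellis, Focardi and Ghinassi [DFG] proved regularity up to the tip, and [DF] added the fidelity term. In 2026 Deangelis [Dea] and OpenAI [OAI] proved the planar Mumford–Shah conjecture.

For $n\ge3$, $\varepsilon$-regularity theorems are known where the Dirichlet energy is a lower-order term. This is the case near hyperplanes (Ambrosio, Fusco and Pallara [AP]) and near the minimal cones of $\mathbb R^3$ (Lemenant [Lem1]). At a crack front the two terms of the energy have the same size. Lemenant [Lem2] proved that if the singular set of a global minimizer in $\mathbb R^3$ lies in a half-plane and touches its edge, then it is that half-plane. Lemenant and Mikayelyan [LM] studied the critical points $U+\delta y$. To my knowledge, no regularity theorem at a crack front was known in any dimension $n\geq 3$.

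### 1.3 New results

**Theorem 1.** *Let $n\ge2$ and $0<\beta\le1$. There are $\alpha,\varepsilon,r_0,C>0$, depending only on $n$ and $\beta$, with the following property. Let $u$ be an $(\varepsilon,\beta)$-almost minimizer in $B_1$ such that*
$$\operatorname{dist}_{\mathcal H}(K\cap B_1,H\cap B_1)\le\varepsilon .$$
*Then there are $f:\mathbb R^{n-1}\to\mathbb R$ and $g:\mathbb R^{n-2}\to\mathbb R$, with $C^{1,\alpha}$ norms at most $C$, such that*
$$K\cap B_{r_0}=\{x_2=f(x_1,y),\ x_1\le g(y)\}\cap B_{r_0}.\tag{1.1}$$
*The front $\Gamma=\{x_2=f(x_1,y),\ x_1=g(y)\}$ meets $B_{r_0/2}$. For each $x\in\Gamma\cap B_{r_0}$ there is a unique flat front $V_x$, with edge through $x$, such that*
$$d\big(u_{x,r},(V_x)_{x,r};B_1\big)\le Cr^\alpha\qquad(0<r\le r_0).\tag{1.2}$$
*For $\Lambda$-minimizers with $\Lambda\le\varepsilon$, one may take any $\alpha<1/2$, with constants depending on $n$ and $\alpha$. In this case*
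$$|\nabla u(x)|^2=\frac{1+O(\operatorname{dist}(x,\Gamma)^\alpha)}{2\pi\operatorname{dist}(x,\Gamma)}\qquad\text{in }B_{r_0}\setminus K.\tag{1.3}$$

Formula (1.3) is Griffith's criterion at every point of the front. It gives the optimal integrability $\nabla u\in L^{4,\infty}(B_{r_0})$.

**Corollary 2 (rigidity).** *Let $u$ be a minimizer in $\mathbb R^n$. Suppose there are radii $R_j\to\infty$ and rotated copies $H_j$ of $H$ with $\operatorname{dist}_{\mathcal H}(K\cap B_{R_j},H_j\cap B_{R_j})\le\varepsilon(n) R_j$. Then $u$ is a flat front.*

**Corollary 3.** *Let $u$ be an almost minimizer and $x\in K$. Suppose that $n=2$, or that $n=3$ and some blow-up limit of $(u,K)$ at $x$ is invariant under translations in one direction. Then, near $x$, the set $K$ is $C^{1,\alpha}$-diffeomorphic to a hyperplane, a half-hyperplane, or three half-hyperplanes meeting at $120^\circ$.*

For $n=2$, Corollary 3 is the Mumford–Shah conjecture for almost minimizers. It is the only statement here that uses [Dea]. We do not classify all singularities for $n\ge3$, and we do not address higher regularity of $\Gamma$.

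### 1.4 Method

No general monotonicity formula is available, and nothing is known a priori about $K$ near the edge. We work with the **tilt measure**
$$\mu=|\nabla_yu|^2\,dx+|\nu_y|^2\,\mathcal H^{n-1}\llcorner K .$$
Section 3 solves the linearized problem, using the fact that the second variation at $U$ is a sum of squares. Section 4 shows that each slice $\{y=\text{const}\}$ looks like a cracktip down to a scale at which $\mu$ is large. Section 5 proves a Caccioppoli inequality for $\mu$. It comes from comparing the Noether identity for scaling with the minimality of the planar cracktip on each slice: the first-order terms cancel exactly. Sections 6 and 7 deduce decay and regularity.

Several ideas are borrowed. The polar parametrization, and the use of translation and rotation identities to exclude slow modes, come from [DFG]. The scaling identity extends the planar identity of David–Léger [DL] and Maddalena–Solimini. Slices were compared with the cracktip in [LM]. The general scheme follows Allard [All] and Simon [Sim]. The penalization in Section 7 is in the spirit of Ekeland's principle and of [CL].

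## 2. Preliminaries

Let $\mathbb D_r\subset\mathbb C$ and $B'_r\subset\mathbb R^m$ denote discs and balls. Put $Q_r(y)=\mathbb D_r\times B'_r(y)$ and $Q_r=Q_r(0)$. If $n=2$, the variable $y$ is absent and $\mu=0$. We write $[u]_M$ for the truncation of $u$ at $\pm M$.

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and put $\chi_\sigma(r)=\chi(r/\sigma)$. Unless indicated otherwise, constants depend only on $n$ and on the exponents in Theorem 1.

### 2.1 Known facts

Besides standard elliptic estimates and the compactness, semicontinuity and slicing theorems for $SBV$ [AFP], we use three results. In the first two, $u$ is an almost minimizer near $\overline{B_r(x)}$.

**(F1) Density bounds** ([DCL], [Dav]). If $\omega r^\beta\le1$, then $E(u,B_r(x))\le Cr^{n-1}$. If $x\in K$ and $\omega r^\beta$ is small, then $E(u,B_r(x))\ge r^{n-1}/C$. Moreover $\mathcal H^{n-1}(K\setminus S_u)=0$.

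**(F2) Flat points** ([AP]; see also [Dav, §75]). There are $\epsilon,c,\alpha_*>0$ with the following property. Suppose that $x\in K$, that $K\cap B_r(x)$ lies within $\epsilon r$ of a hyperplane, and that $r^{1-n}\int_{B_r(x)}|\nabla u|^2+\omega r^\beta\le\epsilon$. Then in $B_{cr}(x)$ the set $K$ is a $C^{1,\alpha_*}$ graph, with scale-invariant bounds.

**(F3) The planar cracktip** ([BD]; for the second part see also [DF, Theorem 1.4.6]). The function $U$ is a minimizer in $\mathbb R^2$. Conversely, let $u$ be a minimizer in $\mathbb R^2$ with $\nabla u\not\equiv0$. If all components of $K$ but one lie in a bounded set, then $u$ is a flat front.

Define the stress tensor
$$T=(|\nabla u|^2I-2\nabla u\otimes\nabla u)\,dx+(I-\nu\otimes\nu)\,\mathcal H^{n-1}\llcorner K .$$
A $\Lambda$-minimizer satisfies
$$\Big|\int T:DX\Big|\le\Lambda\Big(\int|X||\nabla u|+\int_K|X|\Big),\qquad \Big|\int\nabla u\cdot\nabla\psi\Big|\le\Lambda\int|\psi| \tag{2.1}$$
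for $X\in C_c^\infty(\Omega;\mathbb R^n)$ and for bounded $\psi\in H^1(\Omega\setminus K)$ with compact support in $\Omega$.

For the second inequality, compare $u$ with $u+s\psi$. For the first, compose $u$ with the flow of $X$. Along a flow line that avoids $K$, the change of $u$ is bounded by the integral of $|\nabla u|$. By the area formula, the points whose flow line meets $K$ within time $s$ have measure at most $|s|\int_K|X|+o(s)$.

**Lemma 2.1.** *Let $u_j$ be $(\omega_j,\beta)$-almost minimizers with $\omega_j\to0$, converging locally in measure to $u\in SBV_{\rm loc}$. Then $u$ is a minimizer in every ball compactly contained in the domain, $|\nabla u_j|^2dx\rightharpoonup|\nabla u|^2dx$, and $K_j\to K$ locally in the Hausdorff sense.*

*Proof.* Pass to a subsequence with $E(u_j,\cdot)\rightharpoonup\mathfrak m$. Semicontinuity, applied to truncations, gives $\mathfrak m\ge E(u,\cdot)$.

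Let $\{u'\ne u\}\Subset B_s$. Along a further subsequence, for almost every $s$ we have $\mathfrak m(\partial B_s)=0$ and $\mathcal H^{n-1}(\partial B_s\cap\{|u_j-u|>1\})\to0$. Take $s'>s$ and a cutoff $\psi\in C_c^\infty(B_{s'})$ equal to $1$ near $\overline{B_s}$. Compare $u_j$ with the function equal to
$$u'\ \text{ in }B_s,\qquad u_j+\psi\,[u-u_j]_1\ \text{ outside }B_s. \tag{2.2}$$
This gives $\mathfrak m(B_s)\le E(u',B_s)+C\mathfrak m(\overline{B_{s'}}\setminus B_s)$. Let $s'\downarrow s$. Then $u$ is a minimizer, and the choice $u'=u$ gives $\mathfrak m=E(u,\cdot)$.

Both parts of the energy are lower semicontinuous, so each converges. Since $u$ is harmonic off $K$, the lower bound in (F1) shows that limits of points of $K_j$ lie in $K$. If a ball misses infinitely many $K_j$, then $u$ is $H^1$ there, so the ball misses $K$. ∎

### 2.2 Polar representation

Put $t=\log r$. A *shell* is a connected open subset of $\{z\neq0\}$ invariant under rotations of $z$. A *standard shell* has the form $\{r_1<r<r_2,\ |y|<r_3\}$ with $r_1>0$.

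We say that $u$ is **represented** on a shell by $W=(w,\vartheta)$ if, in that shell,
$$K=\{(-re^{i\vartheta(t,y)},y)\},\qquad u(re^{i(\phi+\vartheta(t,y))},y)=\hat u:=U+w(t,\phi,y)\quad(|\phi|<\pi),$$
where $\vartheta$ is $C^1$ and $w$ is $C^1$ up to $\phi=\pm\pi$. The pair $W$ is unique up to adding a multiple of $2\pi$ to $\vartheta$. With $\mathsf D=(\partial_t,\partial_\phi,r\nabla_y)$, set
$$|W|=\max_\phi|w|+r^{1/2}|\vartheta|,\qquad|\mathsf DW|=\max_\phi|\mathsf Dw|+r^{1/2}|\mathsf D\vartheta| .$$
The quantity $r^{-1/2}|\mathsf DW|$ is invariant under rescaling, under rotations of $z$, and under adding constants to $u$.

The angular derivative of $u$ is $\hat u_\phi$, and
$$ru_r=\hat u_t-\vartheta_t\hat u_\phi,\qquad\nabla_yu=\nabla_yw-\hat u_\phi\nabla_y\vartheta,\qquad \nu\parallel(\vartheta_t,-1,r\nabla_y\vartheta), \tag{2.3}$$
where $\nu$ is written in the cylindrical frame. The energy is
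$$\iiint\big[(ru_r)^2+\hat u_\phi^2+r^2|\nabla_yu|^2\big]\,d\phi\,dt\,dy+\iint r\sqrt{1+|\mathsf D\vartheta|^2}\,dt\,dy. \tag{2.4}$$

If $u,u'$ are represented on $\mathcal S$ by $W,W'$, and $|\mathsf DW|\le r^{1/2}$, then
$$d(u,u';\mathcal S)\le C\int_{\mathcal S}\big(|w-w'|+r^{1/2}|\vartheta-\vartheta'|\big)\,dx. \tag{2.5}$$
Indeed, the variation of $u$ on a circle is at most $Cr^{1/2}$. On a fixed standard shell, and for $W,W'$ small in $C^1$, the reverse inequality also holds, with a constant depending on the shell. This is because $|u-u'|$ is bounded below on the arc between the two cracks.

**Lemma 2.2.** *Let $\mathcal S_1\Subset\mathcal S_2$ be standard shells. There are $\epsilon,C>0$, depending on the shells, such that the following holds for $\Lambda$-minimizers in $\mathcal S_2$ with $\Lambda\le\epsilon$.*

(a) *If $u$ is represented on $\mathcal S_2$ with $|\mathsf DW|\le\epsilon$, then $\|W\|_{C^{1,1/2}(\mathcal S_1)}\le C(\|W\|_{L^1(\mathcal S_2)}+\Lambda)$.*

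(b) *If $d(u,U;\mathcal S_2)\le\epsilon$, then $u$ is represented on $\mathcal S_1$, and $\|W\|_{C^{1,1/2}(\mathcal S_1)}\le C(d(u,U;\mathcal S_2)+\Lambda)$.*

*Proof.* (a) By (2.1), $|\Delta u|\le\Lambda$ off $K$, with Neumann conditions on both sides of $K$. Integrating by parts in (2.1), the weak mean curvature of $K$ is bounded by $\big||\nabla u^+|^2-|\nabla u^-|^2\big|+\Lambda$. By (2.3) this is at most $C|\mathsf DW|+\Lambda$.

Constant functions $\vartheta$ describe minimal surfaces. So the $W^{2,2n}$ estimate for the mean curvature equation with small gradient bounds $\mathsf D\vartheta$ in $C^{1/2}_{\rm loc}$ by $C(\sup|\mathsf DW|+\Lambda)$. By (2.4), $w$ solves a linear conormal problem with $C^{1/2}$ coefficients. Its right side is the sum of an $O(\Lambda)$ term and the divergence of a field of $C^{1/2}$ norm $O(\|\mathsf D\vartheta\|_{C^{1/2}})$. Schauder estimates give
$$\|W\|_{C^{1,1/2}(\mathcal S')}\le C\operatorname{dist}(\mathcal S',\partial\mathcal S'')^{-k}\big(\|W\|_{C^1(\mathcal S'')}+\Lambda\big)$$
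for intermediate standard shells $\mathcal S'\Subset\mathcal S''$, with $k=k(n)$. Interpolate $C^1$ between $C^{1,1/2}$ and $L^1$, and absorb by the usual iteration over shells.

(b) Let $u_j\to U$ in measure, with $\Lambda_j\to0$. By Lemma 2.1, (F2) applies at a fixed small scale near each point of $H\cap\mathcal S_2$. So the sets $K_j$ are locally graphs, bounded in $C^{1,\alpha_*}$ and converging to $H$ in $C^1$. Schauder estimates give $C^1$ convergence of $u_j$ on each side. Hence, for small $\epsilon$, $u$ is represented on an intermediate shell with $W$ small in $C^1$. Now use (a) and the reverse of (2.5). ∎

## 3. The linearized problem

### 3.1 The equations

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(-\pi,\pi)$. Put $\mathsf s=\sin\frac\phi2$ and $\mathsf c=\cos\frac\phi2$. We also describe $W=(w,\vartheta)$ by the variables
$$h=\tfrac a2r^{1/2}\vartheta,\qquad v=w-h\mathsf c,$$
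and we write $\|W\|=\|v\|+|h|$. Define
$$\mathsf A=w_\phi-\vartheta_tU_t=v_\phi-h_t\mathsf s,\qquad \mathsf B=w_t-\vartheta_tU_\phi=v_t+\tfrac12h\mathsf c,$$
$$P=\langle\mathsf A,\mathsf s\rangle,\qquad R=\langle\mathsf B,\mathsf c\rangle,\qquad\Phi=\langle\mathsf B,1\rangle,\qquad q=\langle v,\mathsf s\rangle .$$
Note that $\langle\mathsf A,\mathsf c\rangle=q/2$ and $\langle\mathsf B,\mathsf s\rangle=q_t$.

The quadratic terms of (2.4) that contain no $y$-derivatives are
$$\int(\mathsf B^2-2U_t\vartheta_tw_\phi+w_\phi^2)\,d\phi+\tfrac r2\vartheta_t^2 .$$
Since $\|U_t\|^2=r/2$, the whole quadratic part is a sum of squares:
$$\iint\Big(\|\mathsf A\|^2+\|\mathsf B\|^2+r^2\|\nabla_yv\|^2+\pi r^2|\nabla_yh|^2\Big)\,dt\,dy. \tag{3.1}$$
Its Euler–Lagrange system is
$$\mathsf A_\phi+\mathsf B_t=F,\qquad\mathsf A|_{\phi=\pm\pi}=0,\qquad P_t+\tfrac12R=G, \tag{3.2}$$
with $F=-r^2\Delta_yv$ and $G=\pi r^2\Delta_yh$. We call its solutions **Jacobi fields**.

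Varying $(w,\vartheta)$ shows that the first variation of (2.4) at a $\Lambda$-minimizer is $O(\Lambda)$. Consequently, suppose that $W_j$ represent $\Lambda_j$-minimizers, that $\kappa_j\to0$ and $\Lambda_j=o(\kappa_j)$, and that $W_j/\kappa_j\to W$ in $C^1_{\rm loc}$. Then $W$ is a Jacobi field.

Written out, the system says that $v$ is harmonic, that $v_\phi(\pm\pi)=\pm h_t$, and that
$$h_{tt}-\tfrac14h+r^2\Delta_yh=\tfrac1\pi\partial_t\big(v|_{\phi=\pi}+v|_{\phi=-\pi}\big).$$
Alternating Schauder estimates for $h$ and $v$ shows that Jacobi fields are smooth for $r>0$, up to $\phi=\pm\pi$. As in Lemma 2.2, they satisfy scale-invariant interior estimates in terms of their $L^2$ norm.

In the variables $(v,h)$ put
$$J_0=(1,0),\quad J_1=r^{-1/2}(\mathsf s,0),\quad J_2=r^{-1/2}(\mathsf c,1),\quad J_3=r^{1/2}(-\mathsf c,1).$$
The fields $J_0$ and $J_3$ correspond to adding a constant and to rotating $z$. They satisfy $\mathsf DW=0$. On a standard shell, $U(z+p)$ with $p=p_1+ip_2$ is represented by
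$$\tfrac a2(-p_1J_1+p_2J_2)+O(|p|^2). \tag{3.3}$$

### 3.2 The planar system

In this subsection $W$ is a smooth solution of (3.2) in the variables $(t,\phi)$, with given right sides $F,G$. Define four **charges**:
$$\mathcal C_0=\Phi,\quad\mathcal C_1=r^{-1/2}(q_t+\tfrac12q),\quad\mathcal C_2=r^{-1/2}(P-R),\quad\mathcal C_3=r^{1/2}(P+R).$$
They vanish on every $J_i$. Pairing the first equation of (3.2) with $1,\mathsf s,\mathsf c$, and using the other two, gives
$$\begin{aligned}\mathcal C_0'&=\langle F,1\rangle,&\mathcal C_1'&=r^{-1/2}\langle F,\mathsf s\rangle,\\ \mathcal C_2'&=r^{-1/2}(G-\langle F,\mathsf c\rangle),&\mathcal C_3'&=r^{1/2}(G+\langle F,\mathsf c\rangle),\end{aligned} \tag{3.4}$$
where primes denote $t$-derivatives.

Let $\Pi$ be the orthogonal projection onto $\{1,\mathsf c,\mathsf s\}^\perp$, and write
$$v=v^\perp+c_0+c_1\mathsf c+\tfrac q\pi\mathsf s,\qquad v^\perp=\Pi v .$$
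Let $\mathsf A_0$ be the component of $\mathsf A$ orthogonal to $\mathsf s$ and $\mathsf c$. Since $v^\perp_\phi\perp\mathsf c$, we have $v_\phi^\perp=\mathsf A_0+\lambda\mathsf s$ for some $\lambda(t)$.

The functions $\cos k\phi$ and $\sin k\phi$, for $k=\frac12,\frac32,\dots$, form an orthogonal basis, and $\mathsf A_0$ involves only $k\ge\frac32$. So its termwise primitive $I$ satisfies $\|I\|\le\frac23\|\mathsf A_0\|$. Also $v^\perp-I=\text{const}-2\lambda\mathsf c$. Hence $v^\perp=\Pi I$, and
$$\|v^\perp\|\le\tfrac23\|\mathsf A_0\|,\qquad|\lambda|\le C\|\mathsf A_0\| .$$
Next, $v_{tt}^\perp=\Pi\mathsf B_t=\Pi(F-\mathsf A_\phi)$. An integration by parts gives
$$\begin{aligned}\langle v^\perp_{tt},v^\perp\rangle&=\|\mathsf A_0\|^2+\lambda P+\langle F,v^\perp\rangle\\&\ge\tfrac89\|\mathsf A_0\|^2-C(P^2+\|F\|^2)\ \ge\ 2\|v^\perp\|^2-C(P^2+\|F\|^2).\end{aligned} \tag{3.5}$$

Finally, the component of $\mathsf B$ in the span of $1$ and $\mathsf c$ is $c_0'+(c_1'+\frac12h)\mathsf c$, while $P=\pi(\lambda-h'-\frac12c_1)$. Therefore
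$$|c_0'|+\big|(c_1\pm h)'\pm\tfrac12(c_1\pm h)\big|\le C\big(|\Phi|+|P|+|R|+\|\mathsf A_0\|\big). \tag{3.6}$$

**Lemma 3.1.** *Let $F=G=0$ and $|\mathsf DW|\le r^{-1/4}$ for $0<r<r_*\le\infty$. If $r_*<\infty$, assume that $W$ is a linear combination of the $J_i$ near $r=r_*$. Then $\mathsf DW=0$.*

*Proof.* The charges are constant by (3.4). If $r_*<\infty$, they vanish near $r_*$. If $r_*=\infty$, use $|\mathsf A|+|\mathsf B|\le Cr^{-1/4}$, letting $r\to\infty$ for $\mathcal C_0,\mathcal C_1,\mathcal C_2$ and $r\to0$ for $\mathcal C_3$. In both cases all charges vanish.

By (3.5), the function $k=\|v^\perp\|$ satisfies $k''\ge2k$ where it is positive. Also $k=\|\Pi w\|\le Cr^{-1/4}$, and $k=0$ near $r_*$ if $r_*<\infty$. For $\epsilon>0$, the function $k-\epsilon\cosh t$ cannot have a positive maximum. So $v^\perp=0$, and hence $\mathsf A_0=0$.

Now (3.6) and $\mathcal C_1=0$ show that $W$ is a combination of the $J_i$. The growth bound as $r\to0$ excludes $J_1$ and $J_2$. ∎

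Let $W^\circ=(v-\frac q\pi\mathsf s,h)$, and let $\mathsf A^\circ,\mathsf B^\circ$ be the corresponding quantities.

**Lemma 3.2.** *Suppose that $\|W\|\le r^{-1}$ and $\|F\|+|G|\le r$ for $r\le1$. Then the charges have limits as $r\to0$. If these limits vanish, there are numbers $|\lambda_i|\le C$ such that*
$$\Big\|W-\sum_{i=0}^3\lambda_iJ_i\Big\|\le Cr\quad(r\le1),\qquad\int_{t-1}^t\big(\|\mathsf A^\circ\|^2+\|\mathsf B^\circ\|^2\big)\le Ce^{2t}\quad(t\le-1).$$

*Proof.* The right sides in (3.4) are integrable at $t=-\infty$. So the limits exist, and if they vanish then
$$|\Phi|+|P|+|R|+|q_t+\tfrac12q|\le Cr .$$
By (3.5), $k=\|v^\perp\|$ satisfies $kk''\ge2k^2-C_0r^2$ where $k>0$. Let $b=C_1r+\epsilon r^{-5/4}$ with $C_1$ large. Then $k<b$ at $t=0$ and near $t=-\infty$. At a positive maximum of $k-b$ we would have $k''\le b''\le\frac{25}{16}k$. This gives $\frac7{16}k^2\le C_0r^2$, contradicting $k>C_1r$. Letting $\epsilon\to0$, we get $k\le C_1r$.

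Integrate $\frac12(k^2)''=\|v_t^\perp\|^2+\langle v^\perp_{tt},v^\perp\rangle$ against a cutoff, and use (3.5) again. This gives
$$\int_{t-1}^t\big(\|v_t^\perp\|^2+\|\mathsf A_0\|^2\big)\le Ce^{2t}.$$
Together with the bounds on $\Phi,P,R$, this is the second estimate. Integrating (3.6) and $q_t+\frac12q=O(r)$ from $-\infty$ gives
$$c_0=\lambda_0+O(r),\qquad q=\pi\lambda_1r^{-1/2}+O(r),$$
$$h+c_1=2\lambda_2r^{-1/2}+O(r),\qquad h-c_1=2\lambda_3r^{1/2}+O(r).$$
Evaluation at $t=-1$ bounds the $\lambda_i$. ∎

### 3.3 Jacobi fields in $\mathbb R^n$

**Proposition 3.3.** *Let $W$ be a Jacobi field in $Q_1\setminus\{z=0\}$ with $\int_{Q_1}\|W\|^2dx\le1$. Assume that*
$$\lim_{\sigma\to0}\iint\frac{d\chi_\sigma}{dr}\,\psi(y)\,\mathcal C_i\,dr\,dy=0\qquad(0\le i\le3,\ \psi\in C_c^\infty(B_1')). \tag{3.7}$$
*Then there is a field*
$$J=\lambda_0J_0+\ell_1(y)J_1+\ell_2(y)J_2+\lambda_3J_3, \tag{3.8}$$
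*with $\ell_1,\ell_2$ affine and all coefficients bounded by $C$, such that*
$$\|W-J\|\le C\big(r+|y|+|y|^2r^{-1/2}\big)\qquad\text{in }Q_{1/8}.$$

*Proof.* We mollify $W$ in $y$ and prove the estimate uniformly in the mollification parameter. The general case follows by passing to the limit.

After mollification, each $y$-derivative of $W$ is a Jacobi field whose slices are bounded in $L^2(dz)$. By the interior estimates it is $O(r^{-1})$. Lemma 3.2 therefore applies to each slice of each $y$-derivative, and the limits of the charges vanish by (3.7). At this stage the constants depend on the mollification.

We claim that, with a dimensional constant,
$$\int\zeta^2\|\nabla_yW\|^2dx\le C\int|\nabla\zeta|^2\|W\|^2dx \tag{3.9}$$
for every cutoff $\zeta(r,y)$ supported in $Q_{1/2}$ and independent of $r$ near $r=0$.

The function $\mathsf g=r^{1/2}q$ is bounded, and $\mathsf g_r=\mathcal C_1\to0$ as $r\to0$. By (3.4), $\mathsf g_{rr}+\Delta_y\mathsf g=0$. The usual Caccioppoli inequality for $\mathsf g$, in the measure $dr\,dy$, is (3.9) for the Jacobi field $(\frac q\pi\mathsf s,0)$.

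The remainder $W^\circ$ is also a Jacobi field. Test its equation with $\zeta^2\xi_l(t)W^\circ$, where $\xi_l$ rises from $0$ to $1$ on $[-l-1,-l]$. By Lemma 3.2, the terms containing $\xi_l'$ are bounded by
$$C\iint_{-l-1<t<-l}(\|\mathsf A^\circ\|+\|\mathsf B^\circ\|)\,\|W^\circ\|\,dt\,dy=O(e^{-l/2}).$$
Let $l\to\infty$. Since (3.1) is a sum of squares, Cauchy–Schwarz gives
$$\iint\zeta^2r^2\|\nabla_yW^\circ\|^2\,dt\,dy\le C\iint(\zeta_t^2+r^2|\nabla_y\zeta|^2)\,\|W^\circ\|^2\,dt\,dy .$$
As $dx=r^2dt\,d\phi\,dy$, this proves (3.9).

Apply (3.9) to successive $y$-derivatives, and use the Sobolev embedding in $y$ and the interior estimates. This gives $\|\nabla_y^kW\|\le C_kr^{-1}$ in $Q_{1/8}$, now with dimensional constants. Lemma 3.2 then yields
$$W(\cdot,0)=\sum\lambda_iJ_i+O(r),\qquad\partial_{y_j}W(\cdot,0)=\lambda_{1j}J_1+\lambda_{2j}J_2+O(1),\qquad\nabla_y^2W=O(r^{-1/2}).$$
Taylor's formula in $y$ completes the proof. ∎

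## 4. Estimates on slices

In this section $u$ is a $\Lambda$-minimizer in $Q_{10}$, and
$$\delta=d(u,U;Q_{10})+\Lambda^{1/2}.$$
For $|y|<2$ define
$$N(y)^2=\delta^2+\sum_{k\ge0}2^{k(m-1/2)}\mu\big(\mathbb D_2\times B'_{2^{-k}}(y)\big).$$
By the definition and Fubini's theorem,
$$\mu(\mathbb D_2\times B_s'(y))\le CN(y)^2s^{m-1/2}\quad(s\le1),\qquad\int_{B_2'}N^2\le C\big(\delta^2+\mu(Q_3)\big). \tag{4.1}$$

**Lemma 4.1.** *For every small $\epsilon>0$ there are $\delta_0,\tau>0$ with the following property. If $\delta\le\delta_0$ and $|y_0|<2$, then there are $p\in\mathbb C$ and $\rho\ge0$ such that:*

(i) *$|p|+\rho\le\epsilon$, and $u(\cdot+(p,y_0))$ is represented on $\{\rho<r<1,\ |y|<r\}$ with $|\mathsf DW|\le\epsilon r^{1/2}$;*

(ii) *$\rho=0$, or $\mu(B_\rho(p,y_0))\ge\tau\rho^{n-1}$.*

*Proof.* **Step 1: chains.** Call $c+U(e^{-i\theta}(z-p))$ a *vertical front* with tip $p$. Let $r_k=2^{-k}$, and let $\eta>0$ be small depending on $\epsilon$. A *chain* is a finite or infinite sequence of vertical fronts $V_0=U,V_1,\dots$ whose tips $p_k$ satisfy $|p_{k+1}-p_k|\le r_k$ and
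$$d\big(u_{(p_k,y_0),r_k},(V_k)_{(p_k,y_0),r_k};Q_4\big)\le\eta .$$
Consecutive fronts are $C\eta$-close in measure at scale $r_k$. Hence $|p_{k+1}-p_k|\le\eta'r_k$, where $\eta'\to0$ as $\eta\to0$.

Let $p$ be the last tip, or the limit of the tips. For every index $k$ of the chain, $u_{(p,y_0),r_k}$ is $(\eta+C\eta')$-close on $Q_3$ to a vertical front with tip $0$. By Lemma 2.2(b), it is represented on $\{\frac14<r<1,\ |y|<1\}$ with $|\mathsf DW|\le\epsilon r^{1/2}$. By uniqueness, these representations fit together.

Let $L$ be a large integer. Choose $\delta_0\le1/L$ so small that $V_0=\dots=V_{2L}=U$ is a chain, and extend this chain for as long as possible. If it never ends, take $\rho=0$. If it ends at index $k$, take $\rho=2^Lr_k$. Then (i) holds for large $L$. It remains to show that, for some such $L$, every chain of this kind that ends at an index $k$ satisfies
$$\mu(B_{2^Lr_k}(p,y_0))\ge r_k^{n-1}/L .$$

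**Step 2: a planar limit.** Otherwise there are counterexamples with $L_j\to\infty$. Rescale each by its last radius about $(p,y_0)$. Then rotate and subtract a constant, so that the last front becomes $U$. We obtain $\Lambda_j$-minimizers $u_j$, on domains exhausting $\mathbb R^n$, such that $\Lambda_j\to0$, $\mu_j\to0$ locally, and $d(u_j,U;Q_4)\le\eta$. They are represented on $\{1<r<2^{L_j},\ |y|<r\}$ with $|\mathsf DW_j|\le\epsilon r^{1/2}$.

By (F1), the truncations of $u_j$ are bounded in $BV_{\rm loc}$. So a subsequence converges almost everywhere to some $\bar u:\mathbb R^n\to[-\infty,\infty]$. For each ball $B$,
$$|D_y[u_j]_M|(B)\le\int_B|\nabla_yu_j|+2M\int_{K_j\cap B}|\nu_y|\to0 .$$
Thus $\bar u=\bar u(z)$. By the representation, $\bar u$ is finite for $|z|>1$. In that region its gradient is not identically zero, and its jump set is a single locally Lipschitz arc going to infinity.

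Fix $M>\sup_{1<|z|<3}|\bar u|$. Let $u_*=[\bar u]_M$ in $\mathbb D_2$, and $u_*=\bar u$ elsewhere. We claim that $u_*$ is a planar minimizer.

Let $\{u'\ne u_*\}\Subset\mathbb D_s$ with $s>3$. Perform the gluing (2.2) in the variable $z$ for $|y|<l$, and leave $u_j$ unchanged for $|y|\geq l$. This is possible because $u_j\to u_*$ locally in measure on $\{|z|>2\}$. The additional jump on $\{|y|=l\}$ has measure $O(s^2l^{m-1})$, and is absent if $m=0$. As in Lemma 2.1, for almost every $s$,
$$|B_l'|\,E(u_*,\mathbb D_s)\le\liminf_jE(u_j,\mathbb D_s\times B_l')\le|B_l'|\,E(u',\mathbb D_s)+Cs^2l^{m-1}.$$
Letting $l\to\infty$ through the integers proves the claim.

By (F3), $u_*$ is a flat front. Its level sets have measure zero, so the truncation was inactive and $\bar u=u_*$. Since $d(\bar u,U;Q_4)\le\eta$ and $\eta$ is small, $\bar u$ is a vertical front with tip in $\mathbb D_1$. Since $u_j\to\bar u$ locally in measure, $\bar u$ extends the $j$-th chain when $j$ is large. This is a contradiction. ∎

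**Lemma 4.2.** *There are $\epsilon_0,C>0$ such that the following holds. If $\delta\le\epsilon_0$, $|y_0|<2$, and $(p,\rho)$ satisfies Lemma 4.1(i) with $\epsilon=\epsilon_0$, then*
$$\mathcal M:=|p|+\sup\big\{r^{1/4}|\mathsf DW|:\ \rho<r<1,\ |y|\le r/4\big\}\le C\big(N(y_0)+\rho^{3/4}\big).$$

*Proof.* By Lemma 2.2(b), we may extend $W$ and normalize $\vartheta$ so that
$$\|W\|_{C^{1,1/2}(\{1/4<r<2,\ |y|<1\})}\le C(\delta+|p|). \tag{4.2}$$
If the lemma fails, there are examples with $\epsilon_j\to0$ and $N_j+\rho_j^{3/4}=o(\mathcal M_j)$, where $N_j$ is the value of $N$ at the base point. Note that $\mathcal M_j\le2\epsilon_j$.

If $|p_j|\ge\mathcal M_j/2$, put $r_j=1$. Otherwise choose a point $(r_j,y_j)$ in the range of the supremum at which $r_j^{1/4}|\mathsf DW_j|\ge\mathcal M_j/4$. In both cases $\mathcal M_j\le4\epsilon_jr_j^{3/4}$, and so $\rho_j/r_j\to0$.

Pass to a subsequence along which $r_j$ converges. Put $s_j=r_j$ if the limit is $0$, and $s_j=1$ otherwise. Rescale by $s_j$ about the tip, keeping the notation $W_j$, and set $\kappa_j=\mathcal M_js_j^{-3/4}\to0$. Then
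$$|\mathsf DW_j|\le\kappa_jr^{-1/4}\qquad\text{for }\rho_j/s_j<r<1/s_j,\quad|y|\le r/4 .$$
By (4.1), the rescaled tilt on bounded parts of the represented region is $O(N_j^2s_j^{-3/2})=o(\kappa_j^2)$. By (2.3), it follows that $\nabla_yW_j=o(\kappa_j)$ in $L^2_{\rm loc}$ on the wider cone $\{|y|<r\}$. Also $\Lambda_j\le N_j^2=o(\kappa_j^2)$.

If $s_j\to0$, rotate and add a constant so that $w_j$ and $\vartheta_j$ vanish at $(t,\phi,y)=0$. If $s_j=1$, use (4.2) instead. In either case, Poincaré's inequality in $y$ bounds $W_j/\kappa_j$ in $L^2_{\rm loc}$ on the wider cone.

By Lemma 2.2(a), a subsequence of $W_j/\kappa_j$ converges in $C^1_{\rm loc}$ near $\{|y|\le r/4\}$. When $s_j=1$, the convergence holds up to $r=1$ by (4.2). The limit $W$ is a Jacobi field independent of $y$, with $|\mathsf DW|\le r^{-1/4}$. It is defined for $0<r<\infty$ if $s_j\to0$, and for $0<r\le1$ if $s_j=1$.

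Suppose $s_j=1$, and let $\bar p=\lim p_j/\mathcal M_j$. The translated function is within $\delta_j=o(\kappa_j)$ of $U(z+p_j)$ in the distance $d$. By (3.3) and the reverse of (2.5),
$$W=\tfrac a2(-\bar p_1J_1+\bar p_2J_2)\qquad\text{for }r>\tfrac14 .$$

In both cases Lemma 3.1 gives $\mathsf DW=0$. If $s_j=1$, this also forces $\bar p=0$. This contradicts either $|p_j|\ge\mathcal M_j/2$ or the choice of $(r_j,y_j)$. ∎

Fix $\epsilon_0$ small, and let $\delta_0\le\epsilon_0$ and $\tau$ be given by Lemma 4.1. For $\delta\le\delta_0$ and each $|y|<2$, choose $p=p(y)$ and $\rho=\rho(y)$ as in that lemma. We will not need these choices to be measurable.

**Corollary 4.3.** *Let $\delta\le\delta_0$ and $|y|<2$. At points $(z,y)$ with $\rho<|z-p|<1$,*
$$|u|\le C,\qquad|u-2z\cdot\nabla_zu|\le\frac{CN(y)}{|z-p|^{1/2}}\ \text{ off }K,\qquad|z\cdot\nu_z|\le CN(y)\ \text{ on }K. \tag{4.3}$$
*Moreover, for $0<\sigma\le\frac14$,*
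$$\int_{\mathbb D_\sigma}\min\{|u-U|,1\}(z,y)\,dz\le C\sigma^{3/2}N(y)+CN(y)^2. \tag{4.4}$$

*Proof.* Write $N=N(y)$ and $s=|z-p|$. Lemma 4.1(ii) and (4.1) give $\rho^{3/4}\le CN$. Apply Lemma 4.2, and integrate inwards starting from (4.2). On the slice we get
$$|p|\le CN,\qquad|W|+|\mathsf DW|\le CNs^{-1/4}.$$
The bound $|\mathsf DW|\le\epsilon_0s^{1/2}$ gives $|u|\le C$ and $|\nabla u|\le Cs^{-1/2}$. Since $U=2U_t$, formula (2.3) gives
$$|u-2(z-p)\cdot\nabla_zu|\le CNs^{-1/4},\qquad|(z-p)\cdot\nu_z|\le s|\vartheta_t|\le CN .$$
Together with $|p|\le CN$, these imply (4.3).

If $|p|>\sigma$, the integral in (4.4) is at most $\pi\sigma^2\le CN^2$. Otherwise $\mathbb D_\sigma\subset\mathbb D_{2\sigma}(p)$. The disc $\mathbb D_\rho(p)$ contributes at most $\pi\rho^2\le CN^2$. Outside that disc, the slice version of (2.5) bounds the distance from $u$ to $U(\cdot-p)$ by $CN\sigma^{7/4}$. Finally,
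$$\int_{\mathbb D_\sigma}|U(\cdot-p)-U|\le|p|\,|DU|(\mathbb D_{2\sigma})\le CN\sigma^{3/2}.\qquad∎$$

## 5. The Caccioppoli inequality

**Lemma 5.1.** *Let $u$ be a $\Lambda$-minimizer in $Q_{10}$ with $\Lambda\le1$, and let $\delta$ be as in Section 4. For every $\epsilon>0$,*
$$\mu(Q_1)\le\epsilon\,\mu(Q_3)+C_\epsilon\delta^2 .$$

*Proof.* Let $\sigma\le\frac14$ be a small number, to be chosen in terms of $\epsilon$. By (F1), we may assume that $\delta$ is small in terms of $\sigma$. Then $u$ is represented on $\{\sigma/2<r<3,\ |y|<3\}$ with $\|W\|_{C^1}\le C_\sigma\delta$. For $r>\frac18$ the constant does not depend on $\sigma$.

Let $\tilde u=[u]_M$, where the dimensional constant $M$ bounds $|u|$ on this shell and in (4.3). Take $\psi\in C_c^\infty(B_2')$ equal to $1$ on $B_1'$, and put $\zeta=\chi(r)\psi(y)^2$.

**Step 1: the scaling identity.** Use (2.1) with $X=\zeta\,(z,0)$ and with the test function $\zeta\tilde u$, and add the results. The trace of $T$ over the $z$-plane is $2|\nabla_yu|^2dx+(1+|\nu_y|^2)\mathcal H^{n-1}\llcorner K$. We obtain
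$$\int\zeta\big(|\nabla\tilde u|^2+2|\nabla_yu|^2\big)+\int_K\zeta(1+|\nu_y|^2)=\iint\psi^2|\chi'(r)|\,\mathcal I(r,y)\,dr\,dy-\mathcal L+O(\delta^2). \tag{5.1}$$
Here $\mathcal L$ collects the terms containing $\nabla\psi$:
$$\mathcal L=\int\chi\,(\tilde u-2z\cdot\nabla_zu)\,\nabla_yu\cdot\nabla\psi^2-\int_K\chi\,(z\cdot\nu_z)\,\nu_y\cdot\nabla\psi^2 .$$
The terms containing $\chi'$ are supported in $1\le r\le2$. Up to an error $O(\delta^2)$, they give
$$\mathcal I=\int_{-\pi}^\pi\big(\hat u_\phi^2-(ru_r)^2+\hat u\,ru_r\big)\,d\phi+r .$$
Insert $\hat u=U+w$ and $ru_r=U_t+\mathsf B+O(\delta^2)$. The terms linear in $\mathsf B$ cancel because $U=2U_t$. Also $2\langle U_\phi,w_\phi\rangle=\frac12\langle U,w\rangle$. Therefore
$$\mathcal I=2r+\langle U,w\rangle+O(\delta^2). \tag{5.2}$$

**Step 2: comparison on slices.** Fix $r\in[1,2]$, and fix $y$ such that the slice $\tilde u(\cdot,y)$ is in $SBV$ with finite energy. Keep this slice in $\mathbb D_r$. Outside $\mathbb D_r$, extend it by the planar function represented by $\xi\cdot(w,\vartheta)|_{(r,y)}$. Here $\xi$ is a radial cutoff equal to $1$ at radius $r$ and to $0$ beyond radius $5/2$.

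Expand the planar version of (2.4). We use that $\langle U_t,U_\phi\rangle=0$, and that $U$ is harmonic with Neumann conditions. The energy of the extension in $\mathbb D_3\setminus\mathbb D_r$ is then
$$2(3-r)-2\langle U_t,w\rangle+O(\delta^2),$$
with the pairing evaluated at radius $r$. By (F3), the total energy in $\mathbb D_3$ is at least $E(U,\mathbb D_3)=6$. Hence
$$E(\tilde u(\cdot,y),\mathbb D_r)\ge2r+\langle U,w\rangle-C\delta^2. \tag{5.3}$$
By slicing and the coarea formula,
$$\int\zeta|\nabla\tilde u|^2+\int_K\zeta\ \ge\iint\psi^2|\chi'(r)|\,E(\tilde u(\cdot,y),\mathbb D_r)\,dr\,dy .$$
The terms of order zero and one in (5.2) and (5.3) are identical. So (5.1) gives $\int\zeta\,d\mu\le C\delta^2+|\mathcal L|$. By Cauchy–Schwarz,
$$\mu(Q_1)\le C\delta^2+CS,\qquad S=\int_{Q_2}|\tilde u-2z\cdot\nabla_zu|^2+\int_{K\cap Q_2}|z\cdot\nu_z|^2. \tag{5.4}$$

**Step 3: the estimate of $S$.** The region $\{r\ge\sigma\}$ contributes at most $C_\sigma\delta^2$, by (2.3). It remains to treat the tube $\{r<\sigma\}$.

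Consider the closed balls with center $(p(y),y)$ and radius $\rho(y)>0$. Choose a disjoint subfamily $\{B_i\}$, with radii $\rho_i$, such that the balls $5B_i$ cover them all. By Lemma 4.1(ii), $\sum\rho_i^{n-1}\le\mu(Q_3)/\tau$.

The ball $5B_i$ meets the tube in volume at most $C\sigma\rho_i^{n-1}$, and it carries energy at most $C\rho_i^{n-1}$. In the tube we have $|\tilde u|\le M$ and $|z|<\sigma$. So these balls contribute at most $C\sigma\mu(Q_3)$.

At each point $(p(y),y)$ with $\rho(y)=0$, the measure $|\nabla u|^2dx$ has positive upper $(n-1)$-density, by Lemma 4.1(i). The set of all points of positive upper density is $\mathcal H^{n-1}$-null, and we discard it.

At all remaining points of the tube, (4.3) holds. At such points of $K$ we have $|\nu_z|\ge\frac12$. In each slice they lie on a curve with a $2$-Lipschitz parametrization by $|z-p|$, so their length in $\mathbb D_\sigma$ is at most $C\sigma$. Also $\int_{\mathbb D_\sigma}|z-p|^{-1}dz\le C\sigma$. By Fubini's theorem and the coarea formula, these points contribute at most $C\sigma\int N^2$.

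With (4.1), we obtain $S\le C\sigma\mu(Q_3)+C_\sigma\delta^2$. Insert this in (5.4) and choose $\sigma$. ∎

**Proposition 5.2.** *Let $u$ be a $\Lambda$-minimizer in $Q_{100}$ with $\Lambda\le1$, and let $\delta=d(u,U;Q_{100})+\Lambda^{1/2}$. Then $\mu(Q_3)\le C\delta^2$.*

*Proof.* Let
$$\Theta=\sup\{s^{n+2}\mu(Q_s(y)):\ s\le3,\ Q_{20s}(y)\subset Q_{100}\},$$
which is finite by (F1). Rescaling by $s\le1$ about a point of the axis multiplies $\delta$ by at most $s^{-n-1/2}$.

Take an admissible cylinder $Q_s(y)$. Its part with $r\ge s/6$ has tilt at most $Cs^{-n-2}\delta^2$. This follows from Lemma 2.2(b) if the rescaled $\delta$ is small, and from (F1) otherwise.

The rest is covered by at most $C(n)$ cylinders $Q_{s/6}(y_i)$ with $y_i\in B_s'(y)$. The cylinders $Q_{s/2}(y_i)$ are admissible. Lemma 5.1, rescaled, therefore gives $\Theta\le C\epsilon\Theta+C_\epsilon\delta^2$. Choose $\epsilon$ small. ∎

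## 6. Decay

Say that a flat front $V'$ is **$\lambda$-close** to $V$ if $V'=c+V\circ\mathcal R$ for an isometry $\mathcal R$ with $|c|+\sup_{B_1}|\mathcal Rx-x|\le\lambda$.

**Proposition 6.1.** *There is $C_1=C_1(n)$ such that for every $\theta\in(0,\frac18)$ there is $\delta_1>0$ with the following property. If $u$ and $\delta$ are as in Proposition 5.2 and $\delta\le\delta_1$, then some flat front $V$ is $C_1\delta$-close to $U$ and satisfies*
$$d(u,V;Q_\theta)\le C_1\theta^{n+1}\delta .$$

*Proof.* It suffices to consider a sequence $u_j$ with $0<\delta_j\to0$, and to prove the conclusion along a subsequence with a dimensional constant.

By Lemma 2.2(b), $u_j$ is eventually represented on each compact subset of $Q_2\setminus\{z=0\}$. Along a subsequence, $W_j/\delta_j$ converges in $C^1_{\rm loc}$ to a Jacobi field $W$. Proposition 5.2 and (4.1) give
$$\mu_j(Q_3)+\int_{B_2'}N_j^2\le C\delta_j^2. \tag{6.1}$$

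**Step 1: $W$ is square integrable.** Fix $r\le\frac18$. For large $j$ and $|y|<1$, Lemma 2.2(b) at scale $r$ and (4.4) give
$$|W_j|(r,y)\le Cr^{-n}d(u_j,U;\mathbb D_{2r}\times B_r'(y))+C\Lambda_j\le Cr^{-1/2-m}\int_{B_r'(y)}N_j+C_r\delta_j^2 .$$
Hence $\int_{B_1'}|W|^2(r,y)\,dy\le C/r$. For $\frac18\le r\le1$ we have $|W|\le C$. So $\int_{Q_1}\|W\|^2dx\le C$.

**Step 2: the charges vanish.** Let $\psi\in C_c^\infty(B_1')$. Use (2.1) with the test function $\chi_\sigma\psi$, and with $X=\chi_\sigma\psi\,(Y,0)$ for $Y\in\{1,i,iz\}$. Since $T$ is symmetric, $T:DY=0$.

Each term containing $\nabla\psi$ has a factor $\nabla_yu_j$ or $\nu_y$. By (F1), the tube $\{r<2\sigma,\ |y|<1\}$ has energy at most $C\sigma$. By Cauchy–Schwarz and (6.1), these terms are at most $C_\psi\sigma^{1/2}\delta_j$.

The remaining terms have the form $\iint\frac{d\chi_\sigma}{dr}\,\psi\,\mathcal F\,dr\,dy$, where $\mathcal F$ is the flux, force or torque through a circle. We drop the index $j$, and write $\simeq$ for equality up to $O_\sigma(\delta_j^2)$. By (2.3),
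$$\begin{aligned}
\mathcal F_{\rm flux}&=\int ru_r\,d\phi\simeq\mathcal C_0,\\
\mathcal F_{1}+i\mathcal F_{i}&\simeq-e^{i\vartheta}\Big[\frac1r\int e^{i\phi}(ru_r+i\hat u_\phi)^2d\phi+1+i\vartheta_t\Big]\simeq a(\mathcal C_1+i\mathcal C_2),\\
\mathcal F_{iz}&\simeq-2\int ru_r\,\hat u_\phi\,d\phi+r\vartheta_t\simeq-a\,\mathcal C_3 .
\end{aligned} \tag{6.2}$$
To check the expansions, use $ru_r\simeq U_t+\mathsf B$ and
$$U_t+iU_\phi=\tfrac{ia}2r^{1/2}e^{-i\phi/2},\qquad\langle w_\phi,\mathsf c\rangle=\tfrac12q,\qquad ar^{-1/2}\langle w_\phi,\mathsf s\rangle=ar^{-1/2}P+\vartheta_t .$$
Divide by $\delta_j$, recall that $\Lambda_j\le\delta_j^2$, and let $j\to\infty$ and then $\sigma\to0$. This proves (3.7) for $W$.

**Step 3: the new front.** Proposition 3.3 gives a field $J$ of the form (3.8) with
$$\int_{Q_\theta}\|W-J\|\,dx\le C\theta^{n+1}.$$
Consider the Killing fields $X=(b+Ly+i\varpi z,\,-L^{T}z)$, where $b\in\mathbb C$, $\varpi\in\mathbb R$, and $L:\mathbb R^m\to\mathbb C$ is linear. Put $V_j=\delta_j\lambda_0+U\circ\exp(\delta_jX)$. By (3.3), we can choose $b,L,\varpi$, bounded by $C$, so that $V_j$ is represented on each standard shell by $\delta_jJ+O(\delta_j^2)$.

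Apply (2.5) on $Q_\theta\cap\{r>\sigma\}$. On $Q_1\cap\{r\le\sigma\}$, (4.4) and (6.1) bound $d(u_j,U)$ by $C\sigma^{3/2}\delta_j+C\delta_j^2$. For large $j$, the $BV$ bound for $U$ gives $d(U,V_j)\le C\sigma^{3/2}\delta_j$ on the same set. Thus
$$\limsup_j\,\delta_j^{-1}d(u_j,V_j;Q_\theta)\le C\theta^{n+1}+C\sigma^{3/2}.$$
Let $\sigma\to0$. ∎

## 7. Proofs of the main results

Fix $\alpha_0\in(\frac13,\frac12)$. We treat the two classes of functions together, with the following notation:

* for $(\omega,\beta)$-almost minimizers, $\kappa=\omega^{1/3}$ and $\alpha_1=\beta/3$;
* for $\Lambda$-minimizers, $\kappa=\Lambda^{1/2}$ and $\alpha_1=\alpha_0$.

Write $\mathbf d(x,r,V)=d(u_{x,r},V_{x,r};B_1)$.

We use two elementary facts about flat fronts whose edges meet $\overline{B_{1/2}}$. If they are $\lambda$-close, then $d(V,V';B_1)\le C\lambda$, by the $BV$ bound. Conversely, if $\lambda=d(V,V';B_1)$ is small, then they are $C\lambda$-close. Indeed, they are $o(1)$-close by compactness. The flat fronts near $U$ form a finite-dimensional family whose parameters correspond injectively to the fields (3.8). The linear bound then follows from the reverse of (2.5).

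### 7.1 Three lemmas

**Lemma 7.1 (one step).** *There are $\theta\in(0,\frac14)$ and $\eta_0,C>0$ with the following property. Let $u$ belong to one of the two classes in $B_2$. Put $\mathbf d=\mathbf d(0,1,U)$, and suppose $\mathbf d+\kappa\le\eta_0$. Then some flat front $V$ is $C(\mathbf d+\kappa)$-close to $U$ and satisfies*
$$\mathbf d(x,\theta,V)\le\theta^{\alpha_0}\mathbf d+C\kappa\qquad\text{for all }|x|\le\theta .$$

*Proof.* We first find a $\kappa^2$-minimizer $u'$ in $B_{1/2}$ with $d(u,u';B_{1/2})\le3\kappa$. If $u$ is a $\Lambda$-minimizer, or if $\omega=0$, take $u'=u$.

Otherwise, let $u'$ minimize
$$E(u',B_1)+\kappa^2d(u',[u]_M;B_1)$$
among functions equal to $[u]_M$ outside $B_{1/2}$. A minimizer exists by truncation and $SBV$ compactness. By the triangle inequality it is a $\kappa^2$-minimizer in $B_{1/2}$.

The function $u'+u-[u]_M$ is a competitor for $u$. We have $E(u',B_1)\le E(u,B_1)$, and $E(u-[u]_M,B_1)\to0$ as $M\to\infty$. So for large $M$,
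$$\kappa^2d(u',[u]_M;B_1)\le E(u,B_1)-E(u',B_1)\le2\omega=2\kappa^3 .$$
For large $M$ we also have $d(u,[u]_M;B_1)\le\kappa$. This gives the required $u'$.

Apply Proposition 6.1 to $u'_{0,1/400}$. We get a flat front $V$, which is $C(\mathbf d+\kappa)$-close to $U$, with
$$d(u,V;B_{2\theta})\le C\theta^{n+1}(\mathbf d+\kappa)+3\kappa .$$
Hence $\mathbf d(x,\theta,V)\le C\theta^{1/2}\mathbf d+C_\theta\kappa$. Choose $\theta$ so that $C\theta^{1/2}\le\theta^{\alpha_0}$. ∎

**Lemma 7.2 (away from the edge).** *Let $u$ belong to one of the two classes in $B_1$, with $\mathbf d+\kappa$ small. In the shell $\{\frac1{16}<r<\frac12,\ |y|<\frac12\}$ we have $K=\{(-re^{i\vartheta(t,y)},y)\}$, where*
$$\|\vartheta\|_{C^{1,\alpha_2}}\le C(\mathbf d+\kappa)^b .$$
*Here $\alpha_2,b>0$ depend only on $n$ and $\beta$. For $\Lambda$-minimizers one may take $\alpha_2=\frac12$ and $b=1$.*

*Proof.* For $\Lambda$-minimizers this is Lemma 2.2(b). For almost minimizers, Lemma 2.1 and (F2) give such a function $\vartheta$ on a slightly larger shell, small in $C^1$ and bounded in $C^{1,\alpha_*}$.

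Suppose $|\vartheta|=l$ at some point. Then a ball of radius $cl$ centered on $H$ misses $K$. By (F1) and Morrey's lemma, $u$ oscillates by at most $Cl^{1/2}$ on the concentric ball of half the radius. On that ball, $U$ jumps across $H$ by an amount bounded below. Hence $\mathbf d\ge cl^n$. Interpolation gives the claim with $\alpha_2=\alpha_*/2$. ∎

**Lemma 7.3 (the first scale).** *Let $\eta>0$. If $\varepsilon$ is small and $u$ satisfies the hypotheses of Theorem 1, then $d(u_{0,\sqrt\varepsilon},c\pm U;B_4)\le\eta$ for some constant $c$ and some choice of sign.*

*Proof.* Take $\varepsilon_j\to0$, and let $u_j$ be the rescaled functions. Their domains exhaust $\mathbb R^n$, and $K_j\to H$. The set $\mathbb R^n\setminus H$ is connected. So, after subtracting constants, a subsequence converges locally in measure to a function $\bar u$ with $\int_{B_s\setminus H}|\nabla\bar u|^2\le Cs^{n-1}$ for all $s$. By Lemma 2.1, $\bar u$ is a minimizer with singular set $H$.

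A difference quotient $e$ of $\bar u$ in a $y$-direction is harmonic off $H$, with Neumann conditions. Hence $|e(z,y)|+|e(\bar z,y)|$ is subharmonic in $\mathbb R^n$. Its mean over $B_s$ is $O(s^{-1/2})$ as $s\to\infty$, so it vanishes. Thus $\bar u=\bar u(z)$.

Separation of variables and the energy bound give $\bar u=c+\lambda U$, and $\lambda\ne0$ because the singular set is $H$. The force through a circle, computed as in (6.2), is $\lambda^2-1$. It vanishes by (2.1), so $\lambda=\pm1$. ∎

### 7.2 Proof of Theorem 1

By Lemma 7.3, we may rescale, subtract a constant and change sign, so that
$$\eta:=d(u,U;B_4)+\kappa$$
is as small as we wish.

**Iteration.** Fix $|y|<1$. Start from $x^0=(0,y)$ and $V_0=U$. Given $x^k$ on the edge of $V_k$, apply Lemma 7.1 to $u_{x^k,\theta^k}$, in coordinates adapted to $V_k$. This gives $V_{k+1}$. Let $x^{k+1}$ be the point where the edge of $V_{k+1}$ meets $\mathbb C\times\{y\}$.

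The rescaled parameter is $\kappa_k=\kappa\theta^{k\beta/3}$ for almost minimizers, and $\kappa_k=\kappa\theta^{k/2}$ for $\Lambda$-minimizers. Since $\beta/3<\alpha_0<\frac12$, induction gives
$$\mathbf d(x^k,\theta^k,V_k)+\kappa_k\le C\eta\,\theta^{k\alpha_1}.$$
The total rotation is at most $C\eta$, so the edges stay uniformly transversal to $\mathbb C\times\{y\}$. Therefore $|x^{k+1}-x^k|\le C\eta\,\theta^{k(1+\alpha_1)}\le\theta^{k+1}$, and the induction continues.

The points $x^k$ converge to a point $x_y=(\gamma(y),y)$ with $|\gamma(y)|\le C\eta$. The fronts $V_k$ converge to a flat front $V_y$ with edge through $x_y$. Summing the increments gives
$$\mathbf d(x_y,r,V_y)\le C\eta\,r^{\alpha_1}\qquad(0<r\le\tfrac12). \tag{7.1}$$
This is (1.2). Uniqueness follows from the homogeneity of flat fronts.

**The front.** Let $|y|,|y'|<\frac1{32}$ and $r=2|x_y-x_{y'}|$. By (7.1), the rescalings of $V_y$ and $V_{y'}$ at $(x_y,r)$ are $C\eta r^{\alpha_1}$-close. Hence
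$$\operatorname{dist}(x_{y'},\operatorname{edge}V_y)\le C\eta\,|x_y-x_{y'}|^{1+\alpha_1}.$$
The directions of the two edges differ by at most $C\eta r^{\alpha_1}$. So do the unit normals $\mathbf n_y,\mathbf n_{y'}$ of the two half-hyperplanes, oriented close to $e_2$.

The edges make an angle $O(\eta)$ with $\{z=0\}$. It follows that $|x_y-x_{y'}|\le2|y-y'|$ and that $\gamma\in C^{1,\alpha_1}$. The tangent space at $x_y$ to the graph $\Gamma$ of $\gamma$ is the edge of $V_y$.

**The crack.** Put $\alpha=\min\{\alpha_1,b\alpha_1,\alpha_2\}$. For $\Lambda$-minimizers, $\alpha=\alpha_0$. Let $x=(z,y)$ with $0<s=|x-x_y|\le\frac18$. Apply Lemma 7.2 at $(x_y,4s)$, in coordinates adapted to $V_y$. The rescaled ball $B_{s/2}(x)$ lies in the shell of that lemma.

It follows that the circle $\{|z-\gamma(y)|=s\}\times\{y\}$ meets $K$ exactly once. If $x\in K$, then $K$ is a $C^1$ hypersurface in $B_{s/2}(x)$, and for $x'\in K\cap B_{s/2}(x)$,
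$$|\nu(x)-\mathbf n_y|\le C\eta^bs^\alpha,\qquad|\nu(x)-\nu(x')|\le C\eta^b|x-x'|^\alpha. \tag{7.2}$$
So each slice of $K$ is a single curve issuing from $\gamma(y)$, with tangent close to $-e_1$. In $Q_{1/32}$, the set $K$ therefore has the form (1.1), with $g=\operatorname{Re}\gamma$.

Now let $x,x'\in K\setminus\Gamma$ with $|x-x'|\ge s/2$. Then $s$, $|x'-x_{y'}|$ and $|x_y-x_{y'}|$ are all at most $C|x-x'|$. Comparing $\nu(x)$, $\mathbf n_y$, $\mathbf n_{y'}$ and $\nu(x')$ in turn gives $|\nu(x)-\nu(x')|\le C|x-x'|^\alpha$. Together with (7.2), this shows that $f$ is $C^{1,\alpha}$ up to the boundary. After shrinking the domain, $f$ and $g$ extend to the whole space.

**The gradient.** Let $u$ be a $\Lambda$-minimizer, and let $x\notin K$ be near the origin. Let $x_y$ be a nearest point of $\Gamma$, and put $s=|x-x_y|$. Then $x-x_y$ is orthogonal to the edge of $V_y$. Apply Lemma 2.2(b) at $(x_y,4s)$, using (7.1). Since $|\nabla U|^2=1/(2\pi r)$, formula (2.3) gives (1.3). Undoing the initial rescaling completes the proof. ∎

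### 7.3 Proof of Corollary 2

Theorem 1, applied in $B_{R_1}$, gives a point $x$ on the boundary of the hypersurface $K$ and a flat front $V_x$. For large $j$ we have $x\in B_{r_0R_j}$. Then $x$ lies on the front given by Theorem 1 in $B_{R_j}$, and by uniqueness the flat front at $x$ is the same. Rescaling (1.2) gives
$$\mathbf d(x,r,V_x)\le C(r/R_j)^\alpha$$
for each fixed $r$. Letting $j\to\infty$ gives $u=V_x$. ∎

### 7.4 Proof of Corollary 3

By [Bon] and [Dav], blow-up limits exist at $x$. They are reduced global minimizers, and their singular sets are nonempty local Hausdorff limits of the rescaled sets. Minimality here is with respect to competitors that preserve separation outside a large ball.

If $n=3$ and the limit is a cylinder, its cross-section is a planar global minimizer. To see this, extend a planar competitor in $\mathbb D_s$ to $\mathbb D_s\times(-l,l)$, add the two end discs to the singular set, and let $l\to\infty$.

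So in both cases we have a planar global minimizer. Suppose first that its singular set disconnects the plane. By [DL], that set is a line or a propeller, and the gradient vanishes. The conclusion then follows from the known $\varepsilon$-regularity theorems: (F2) for a hyperplane, [Dav] for the planar propeller, and [Lem1] for its product with $\mathbb R$.

Otherwise the separation condition is vacuous, and the planar limit is an absolute minimizer. By the classification in [Dea, Theorem 3.4], a planar global minimizer with nonempty singular set and connected complement is a cracktip. Theorem 1 then applies at a sufficiently small scale around $x$. ∎
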